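\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\def\o{\omega}
\def\f{\varphi}
\def\cE{{\cal E}}
\def\cH{{\cal H}}
\def\cI{{\cal I}}
\def\cP{{\cal P}}
\def\cQ{{\cal Q}}
\def\cR{{\cal R}}
\def\cX{{\cal X}}
\def\R{{\bf R}}
\def\C{{\bf C}}
\def\PP{{\bf P}}
\def\MA{{\rm MA}}
\def\PSH{{\rm PSH}}

\begin{document}

\begin{center}
{\Large\bf ON THE CLASSIFICATION OF GEODESIC RAYS\\ IN THE SPACE OF K\"AHLER METRICS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The finite energy geodesic rays in a K\"ahler class, whether or not they are limits of test configurations, are classified by the finite energy probability measures on a compact space of valuations of quasi-plurisubharmonic functions. The measure of a ray is the limit of its volume forms. It is also shown that the solution of the Calabi conjecture takes each ray in one K\"ahler class to a curve asymptotic to a ray in any other, and the limits of Bergman rays are characterized by their measures. The main tool is a bound for the Monge-Amp\`ere mass of envelopes on the product of the manifold with an annulus.
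\end{abstract}

\section{Introduction}

Let $(X,\o)$ be a compact connected K\"ahler manifold of dimension $n$, and $\cH$ the space of K\"ahler metrics in the class of $\o$. With the metric of Mabuchi \cite{M87}, Semmes \cite{S92} and Donaldson \cite{D99}, $\cH$ behaves like a symmetric space of non-compact type, and its geodesic rays form its boundary at infinity. For the finite-dimensional spaces of Bergman metrics, this boundary is described by weighted flags. Phong and Sturm \cite{PS07, PS} attached geodesic rays in $\cH$ to test configurations, and studied their regularity (see also \cite{CTW}). This leaves a basic question: which objects describe {\it all} the rays?

\medskip

The answer is known for the rays which are limits of rays of test configurations. These are called maximal, and their classification has three steps:

\medskip

1) A maximal ray is determined by a function on the Berkovich space of $X$.

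2) This function is determined, up to a constant, by its Monge-Amp\`ere measure.

3) Every probability measure of finite energy arises in this way.

\medskip

The first step is due to Berman, Boucksom and Jonsson \cite{BBJ} (see also \cite{DX}). It relies on multiplier ideal sheaves. The second and third steps make up the non-Archimedean Calabi-Yau theorem of Boucksom and Jonsson \cite{BJ22}, which builds on \cite{BFJ}. Its main ingredient is an orthogonality property of envelopes, which comes from the differentiability of volumes. The theory was extended to K\"ahler classes by Darvas, Xia and Zhang \cite{DXZ}, Mesquita-Piccione \cite{MP}, and Mesquita-Piccione and Witt Nystr\"om \cite{MPWN}.

\medskip

For general rays, already the first step fails. There are non-trivial rays on $\PP^1$ whose function on the Berkovich space is zero \cite{Da17, BBJ}. The Legendre transform of Ross and Witt Nystr\"om \cite{RWN} does apply to all rays. It exchanges a ray for a concave curve of singular potentials, each of which has to solve an extremal problem depending on $\o$. To our knowledge, no analogue of steps 2) and 3) has been available.

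\medskip

In this paper we give the classification for all rays of finite energy, on any compact K\"ahler manifold. Let $u_t$ be a ray, and choose $x\in X$ at random according to the volume form of $u_t$. We show that the numbers $-\psi(x)/t$, where $\psi$ runs over all negative quasi-plurisubharmonic functions, converge jointly in law as $t\to\infty$. The limit is a random valuation. It determines the normalized ray, and every random valuation of finite energy occurs (Theorem \ref{main}). We then show that the identification of two K\"ahler classes given by Yau's theorem \cite{Y78} extends to a homeomorphism of their spaces of rays (Theorem \ref{yau}). Finally, we determine which measures come from limits of Bergman rays (Theorem \ref{bergman}).

\medskip

Ideal sheaves and volumes of divisors are not available for general rays. We replace them by an estimate for envelopes on $X$ times an annulus (Lemma \ref{envelope}). The Monge-Amp\`ere mass of such an envelope is bounded independently of the length of the annulus. It follows that, to leading order, no energy is lost when the envelopes taken at each time separately are replaced by a single subgeodesic.

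\medskip

Several ideas are taken from earlier work. The variational method is that of \cite{BBGZ, BFJ}, with maximizing sequences used as in \cite{BJ22, BJ23}. These last two papers also show, on $X$ and on its Berkovich space, that measures of finite energy do not depend on the polarization. Our space of valuations is modeled on the tropical spectrum of ideals in \cite{BJ22, MP}. Functionals of plurisubharmonic germs with the same algebraic properties were studied by Rashkovskii \cite{R} and by Bao, Guan, Mi and Yuan \cite{BGMY}. Recently, Yau-Tian-Donaldson correspondences for constant scalar curvature metrics have been established in \cite{BJ25, DZ, Tr}. By a theorem of Li \cite{Li}, only maximal rays can destabilize the K-energy, and we do not claim a new existence criterion for such metrics. Our results concern the structure of the whole boundary.

\section{Statement of theorems}

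Put $dd^c={\sqrt{-1}\over2\pi}\partial\bar\partial$, $V=\int_X\o^n$ and $\o_\f=\o+dd^c\f$. We write psh for plurisubharmonic. On the space $\cE^1=\cE^1(\o)$ of $\o$-psh functions of finite energy \cite{GZ}, let
\[
\MA(\f)={\o_\f^n\over V},\qquad
E(\f)={1\over (n+1)V}\sum_{j=0}^n\int_X\f\,\o_\f^j\wedge\o^{n-j}.
\]
Let $d_1$ be the distance of Darvas \cite{Da15}, normalized so that $d_1(\f,\psi)=E(\f)-E(\psi)$ when $\f\geq\psi$. A subscript $\theta$ indicates that $\o$ has been replaced by another K\"ahler form $\theta$.

\medskip

A curve $t\mapsto w_t\in\PSH(X,\o)$ is a {\it subgeodesic} if $w_t(x)$ is an $\o$-psh function of $(x,z)$, where $t=-\log|z|^2$. The geodesic segment between two points of $\cE^1$ is the largest subgeodesic whose boundary values lie below them. Let $\cR(\o)$ be the set of geodesic rays $u:[0,\infty)\to\cE^1$ with $u_0=0$. Let $\cR_0(\o)$ be the subset on which $E(u_t)=0$. Every ray is uniquely of the form $u_t+ct$ with $u\in\cR_0(\o)$. For any two curves in $\cE^1$, set
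\[
d_\infty(\f,\psi)=\limsup_{t\to\infty}{d_1(\f_t,\psi_t)\over t}.
\]
On $\cR(\o)$ this is the chordal metric of Darvas and Lu \cite{DL}.

\medskip

Let $\cQ$ be the cone of quasi-psh functions $\psi\leq0$ on $X$, with $\psi\not\equiv-\infty$. A {\it valuation} is a map $v:\cQ\to[0,\infty]$ such that $v(-1)=0$ and
\begin{equation}\label{axioms}
\begin{gathered}
v(\psi+\chi)=v(\psi)+v(\chi),\qquad v(c\psi)=c\,v(\psi)\quad(c>0),\\
v(\max(\psi,\chi))=\min(v(\psi),v(\chi)).
\end{gathered}
\end{equation}
It follows that $v(\psi)\geq v(\chi)$ whenever $\psi\leq\chi+O(1)$. The Lelong number at a point is an example. The set $\Sigma$ of valuations is closed in $[0,\infty]^{\cQ}$, so it is a compact Hausdorff space. It depends only on the complex manifold $X$.

\medskip

Let $\cP(\o)$ be the set of subgeodesics of the form
\begin{equation}\label{elementary}
w_t=\max_{0\leq i\leq k}(\psi_i+a_it),\qquad a_i\in\R,\quad\psi_i\in\cQ\cap\PSH(X,\o),\quad\psi_0\ \hbox{bounded}.
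\end{equation}
We call them {\it elementary}. To such a curve we associate a number and a continuous function on $\Sigma$,
\begin{equation}\label{hat}
E_\infty(w)=\lim_{t\to\infty}{E(w_t)\over t},\qquad \hat w(v)=\max_i\,(a_i-v(\psi_i)).
\end{equation}
The limit exists because $E(w_t)$ is convex. By Lemma \ref{curves} below, $\hat w$ depends only on $w$. The {\it energy} of a Radon probability measure $\mu$ on $\Sigma$ is
\[
E^*(\mu)=\sup_{w\in\cP(\o)}\Big(E_\infty(w)-\int_\Sigma\hat w\,d\mu\Big)\in[0,\infty].
\]
For example, if $\int v(\psi)\,d\mu(v)\leq C$ for all $\psi\in\cQ\cap\PSH(X,\o)$, then $E^*(\mu)\leq C$, since $E_\infty(w)\leq\max_i a_i$.

\begin{theorem}\label{main}
Let $(X,\o)$ be a compact connected K\"ahler manifold.

\medskip
{\rm(a)} For each $u\in\cR(\o)$ there is a unique Radon probability measure $\mu_u$ on $\Sigma$ such that
\begin{equation}\label{law}
\lim_{t\to\infty}\int_XF\Big(-{\psi_1\over t},\dots,-{\psi_k\over t}\Big)\MA(u_t)
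=\int_\Sigma F(v(\psi_1),\dots,v(\psi_k))\,d\mu_u(v)
\end{equation}
for all $k$, all $\psi_1,\dots,\psi_k\in\cQ$ and all continuous $F:[0,\infty]^k\to\R$.

\medskip
{\rm(b)} The map $u\mapsto\mu_u$ is a bijection from $\cR_0(\o)$ onto the set of Radon probability measures of finite energy on $\Sigma$.

\medskip
{\rm(c)} For $u^j,u\in\cR_0(\o)$, we have $d_\infty(u^j,u)\to0$ if and only if $\mu_{u^j}\to\mu_u$ weakly and $E^*(\mu_{u^j})\to E^*(\mu_u)$.
\end{theorem}

The next theorem shows that the convex structure given by Theorem \ref{main} is the limit of the convex structure on volume forms, and that it is the same for all K\"ahler classes.

\begin{theorem}\label{yau}
Let $\theta$ be any K\"ahler form on $X$. Let $u^1,\dots,u^k\in\cR(\o)$, and let $c_i>0$ with $\sum c_i=1$. Let $\f_t\in\cE^1(\theta)$ be the solution of
\begin{equation}\label{calabi}
\MA_\theta(\f_t)=\sum_ic_i\,\MA(u^i_t),\qquad E_\theta(\f_t)=0.
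\end{equation}
Then there is a unique geodesic ray $u\in\cR_0(\theta)$ with $d_{1,\theta}(\f_t,u_t)=o(t)$, and $\mu_u=\sum c_i\mu_{u^i}$.

For $k=1$ this defines a homeomorphism $\cR_0(\o)\to\cR_0(\theta)$. Both it and its inverse are H\"older continuous on bounded sets. In particular, the set of measures of finite energy on $\Sigma$ does not depend on the K\"ahler class.
\end{theorem}

Now assume that $\o$ is the curvature of a metric $h$ on an ample line bundle $L$. By a {\it Bergman ray} we mean a curve
\begin{equation}\label{bray}
w_t={1\over k}\log\sum_je^{\lambda_jt}|s_j|^2_{h^k},\qquad\lambda_j\in\R,
\end{equation}
where the $s_j\in H^0(X,L^k)$ are finitely many sections with no common zero. Up to a bounded function, these are the usual geodesic rays of Bergman metrics. The rays in their $d_\infty$-closure are the maximal rays \cite{BBJ, DX}. Call $\chi\in\cQ$ {\it algebraic} if $\chi=c\log\sum|g_j|^2_{h^k}$, for some $c>0$ and finitely many $g_j\in H^0(X,L^k)$. For $v\in\Sigma$ and $\psi\in\cQ$, put
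\[
v^{\rm alg}(\psi)=\sup\{v(\chi):\ \chi\ \hbox{algebraic},\ \psi\leq\chi+O(1)\}\ \leq\ v(\psi).
\]

\begin{theorem}\label{bergman}
A ray $u\in\cR(\o)$ is a $d_\infty$-limit of Bergman rays if and only if, for each $\psi\in\cQ$, we have $v(\psi)=v^{\rm alg}(\psi)$ for $\mu_u$-almost every $v$. In particular, if $u$ is such a limit and $\mu_{u'}$ is absolutely continuous with respect to $\mu_u$, then $u'$ is such a limit too.
\end{theorem}

As an illustration, take the example of \cite{Da17, BBJ}. Here $X=\PP^1$, and $\psi\in\cQ$ is such that $\o_\psi$ is a measure without atoms on a compact polar set. Let $u$ be the ray asymptotic to $w_t=\max(\psi,-t)$. Since $\MA(w_t)$ is carried by $\{\psi\leq-t\}$, we have $v(\psi)\geq1$ for $\mu_u$-almost every $v$. But $v^{\rm alg}(\psi)=0$, because $\psi$ has no Lelong numbers.

\section{Proof of Theorem \ref{main}}

The proof has several steps. We begin by listing the known results which we use. The letter $C$ denotes constants which may change from line to line. For $\f,\psi\in\cE^1$ let
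\begin{align*}
I(\f,\psi)&=\int_X(\f-\psi)(\MA(\psi)-\MA(\f)),\\
J(\f,\psi)&=E(\f)-E(\psi)+\int_X(\psi-\f)\MA(\f).
\end{align*}

(A) \cite{Da15, Da19} The space $(\cE^1,d_1)$ is complete, and smooth potentials are dense. The functional $E$ is increasing, $1$-Lipschitz for $d_1$, and upper semicontinuous in $L^1$. We have $\int|\f-\psi|\MA(\f)\leq Cd_1(\f,\psi)$. Hence $I\leq Cd_1$ and $|\sup\f|\leq C(1+d_1(0,\f))$. If $E(\f)=0$, then $d_1(0,\f)\leq C(1+I(0,\f))$.

\medskip
(B) \cite[Section 1]{BBEGZ} We have $0\leq I/(n+1)\leq J\leq I$, and the quasi-triangle inequality $I(\f,\chi)\leq C(I(\f,\psi)+I(\psi,\chi))$. Applied to $J(\rho,\f)+J(\rho,\psi)$ with $\rho=(\f+\psi)/2$, they give, for some $c>0$,
\begin{equation}\label{midpoint}
E\Big({\f+\psi\over2}\Big)\geq{E(\f)+E(\psi)\over2}+c\,I(\f,\psi).
\end{equation}

(C) \cite[Appendix A]{BBJ} Let $\gamma=2^{-n}$ and $M\geq1$. If $\f_1,\f_2,\psi_1,\psi_2$ are at $d_1$-distance at most $M$ from $0$, then
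\begin{equation}\label{holder}
\Big|\int_X(\f_1-\f_2)(\MA(\psi_1)-\MA(\psi_2))\Big|\leq C\,I(\f_1,\f_2)^\gamma I(\psi_1,\psi_2)^\gamma M^{1-2\gamma}.
\end{equation}
Taking $\psi_2=\f_1$ and using (A), we also get
\begin{equation}\label{holder2}
\Big|\int_X(\f_1-\f_2)\MA(\psi_1)\Big|\leq C\,d_1(\f_1,\f_2)^\gamma M^{1-\gamma}.
\end{equation}

(D) Geodesics have constant speed, $E$ is affine along them \cite{Da15}, and the $d_1$-distance between two of them is convex \cite{BDL}. The space $(\cR(\o),d_\infty)$ is a complete metric space, in which the rays with $\sup_X|u_t|=O(t)$ are dense \cite[Theorems 1.3 and 1.5]{DL}.

\medskip
(E) \cite{BT82, GLZ, DDL} Let $f$ be a bounded quasi-continuous function on a compact K\"ahler manifold $(Y,\eta)$. There is a largest $\eta$-psh function $P(f)$ which is $\leq f$ outside a pluripolar set. Its Monge-Amp\`ere measure is carried by $\{P(f)=f\}$. Also, if $\f\leq\psi$ are locally bounded $\eta$-psh functions on an open set, then the Monge-Amp\`ere measure of $\f$ is at most that of $\psi$ on the set $\{\f=\psi\}$.

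\medskip
The first lemma records two consequences of (C), in a form which scales linearly in $M$.

\begin{lemma}\label{estimates}
Let $\f_1,\dots,\f_k\in\cE^1(\o)$ satisfy $d_1(0,\f_i)\leq M$, with $M\geq1$.

\medskip
(i) Let $\theta$ be a K\"ahler form and $\nu\leq2\sum\MA(\f_i)$ a probability measure. Then $\nu=\MA_\theta(\chi)$ for a unique $\chi\in\cE^1(\theta)$ with $E_\theta(\chi)=0$, and $d_{1,\theta}(0,\chi)\leq CM$.

\medskip
(ii) If $E(\f_1)=E(\f_2)$, then $d_1(\f_1,\f_2)\leq C\,I(\f_1,\f_2)^\gamma M^{1-\gamma}$.

\medskip\noindent
The constants depend only on $\o$, $\theta$ and $k$.
\end{lemma}

{\it Proof of Lemma \ref{estimates}.} Choose $A\geq1$ with $\theta\leq A\o\leq A^2\theta$. If $\chi\leq0$ is bounded and $\theta$-psh, then $\chi/A$ is $\o$-psh, and
\[
|E(\chi/A)|\leq C\int_X(-\chi)(A^2\theta+dd^c\chi)^n\leq C|E_\theta(\chi)|.
\]
The last step is the binomial expansion of $((A^2-1)\theta+\theta_\chi)^n$. By decreasing approximation and (A), every $\chi\in\cE^1(\theta)$ satisfies
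\begin{equation}\label{change}
\chi/A\in\cE^1(\o),\qquad d_1(0,\chi/A)\leq C(1+d_{1,\theta}(0,\chi)).
\end{equation}
In particular $\cE^1(\theta)\subset L^1(\nu)$. By \cite{GZ}, this implies that $\nu=\MA_\theta(\chi)$ for some $\chi\in\cE^1(\theta)$, unique up to a constant. Normalize first by $\sup\chi=0$, and let $N=\max(M,|E_\theta(\chi)|)$. Applying (\ref{holder}) to the pairs $(\chi/A,0)$ and $(\f_i,0)$ gives
\[
|E_\theta(\chi)|\leq\int_X(-\chi)\,d\nu\leq2\sum_i\int_X(-\chi)\MA(\f_i)\leq C+CM^\gamma N^{1-\gamma}.
\]
Thus $N\leq CM$, and (i) follows on subtracting $E_\theta(\chi)$ from $\chi$.

For (ii), let $\rho=\max(\f_1,\f_2)$. Since $\f_1\leq\rho\leq CM$, we have $d_1(0,\rho)\leq CM$. The plurifine locality of $\MA$ gives $I(\f_1,\rho)+I(\rho,\f_2)=I(\f_1,\f_2)$. By symmetry, we may assume that $S=\{\f_1\geq\f_2\}$ has mass at least $1/2$ for $\MA(\rho)$. By (i), the normalized restriction of $\MA(\rho)$ to $S$ is $\MA(\chi)$, with $d_1(0,\chi)\leq CM$. Since $\rho=\f_1$ on $S$,
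\begin{align*}
E(\rho)-E(\f_1)&\leq\int_X(\rho-\f_1)\MA(\f_1)\\
&=\int_X(\rho-\f_1)(\MA(\f_1)-\MA(\chi))\leq C\,I(\f_1,\f_2)^\gamma M^{1-\gamma}.
\end{align*}
Finally, $d_1(\f_1,\f_2)\leq d_1(\f_1,\rho)+d_1(\rho,\f_2)=2(E(\rho)-E(\f_1))$. Q.E.D.

\bigskip
We say that a curve $\f_t\in\cE^1$, $t\geq1$, has {\it linear growth} if $d_\infty(0,\f)<\infty$. Put $I_\infty(\f,\psi)=\limsup I(\f_t,\psi_t)/t$. Since $I$ is unchanged by adding constants, Lemma \ref{estimates}(ii) shows that
\begin{equation}\label{dI}
d_\infty(\f,\psi)\leq C\,I_\infty(\f,\psi)^\gamma\qquad\hbox{if }\ E(\f_t)-E(\psi_t)=o(t).
\end{equation}
Here, and in the similar estimates below, $C$ depends on an upper bound for the $d_\infty$-distances from the curves to $0$. We say that $\f$ is {\it asymptotically geodesic} if $d_\infty(\f,u)=0$ for some $u\in\cR(\o)$. By (D), the ray $u$ is unique, and the property passes to $d_\infty$-limits.

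\medskip
The next step is to show that $\cR(\o)$ is the completion of $\cP(\o)$. Parts (i) and (ii) of the following lemma use the constructions of \cite{RWN} and \cite{Da17}.

\begin{lemma}\label{curves}
(i) Let $\xi$ be a subgeodesic on $(0,\infty)$ with $|\xi_t|\leq K(1+t)$, and let $\delta>0$. There is $w\in\cP(\o)$ with $w_t\leq\xi_t$ for $t>0$ and $\xi_t\leq w_t+\delta t+K$ for $t\geq1$.

\medskip
(ii) Every subgeodesic $\xi:(0,\infty)\to\cE^1$ with $\xi_t\leq Kt$ is asymptotically geodesic.

\medskip
(iii) If $w,w'\in\cP(B\o)$ for some $B>0$, and $w_t\leq w'_t$ for all $t>0$, then $\hat w\leq\hat w'$ on $\Sigma$.
\end{lemma}

{\it Proof of Lemma \ref{curves}.} (i) Let $\psi_a=\inf_{t>0}(\xi_t-at)-K\leq0$. By Kiselman's minimum principle \cite{K}, $\psi_a$ is $\o$-psh or identically $-\infty$. It decreases in $a$, and is bounded for $a=-3K$. For $x\in X$ and $t\geq1$, the convex function $s\mapsto\xi_s(x)$ has a subgradient $a\in[-3K,K]$ at $t$. For this $a$ we have $\xi_t(x)=\psi_a(x)+at+K$. Thus we can take $w_t=\max_i(\psi_{a_i}+a_it)$, where $a_i=-3K+i\delta\leq K$ and terms identically $-\infty$ are omitted.

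(ii) Let $u^T$ be the geodesic on $[0,T]$ from $0$ to $\xi_T$. By its definition $u^T\geq\xi$, and therefore $u^T_t$ increases with $T$. Also $E(u^T_t)=tE(\xi_T)/T\leq Kt$. Hence $E(\xi_T)/T$ increases to a finite limit $e$, and $u^T_t$ converges in $d_1$ to some $u_t\geq\xi_t$. By the convexity in (D), $u$ is a geodesic ray. Moreover $d_1(u_t,\xi_t)=et-E(\xi_t)=o(t)$.

(iii) Let $\psi+at$ be one of the terms of $w$, and write $w'_t=\max_j(\psi'_j+a'_jt)$. Let $\Lambda$ be the polytope defined by $\lambda_j\geq0$, $\sum\lambda_j=1$ and $\sum\lambda_ja'_j\geq a$. At every point where all these functions are finite, the duality theorem of linear programming gives
\[
\psi\leq\inf_{t\geq0}\max_j\,(\psi'_j+(a'_j-a)t)=\max_{\lambda\in\Lambda}\sum_j\lambda_j\psi'_j.
\]
In particular $\Lambda$ is not empty. The last maximum may be taken over the finitely many vertices of $\Lambda$. Both sides are then quasi-psh, so the inequality holds everywhere. Given $v\in\Sigma$, (\ref{axioms}) provides a vertex $\lambda$ with $v(\psi)\geq\sum\lambda_jv(\psi'_j)$, where terms with $\lambda_j=0$ are omitted. Hence
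\[
a-v(\psi)\leq\sum_j\lambda_j(a'_j-v(\psi'_j))\leq\hat w'(v).
\]
Q.E.D.

\bigskip
By (ii), elementary curves are asymptotically geodesic. By (i) and (D), every asymptotically geodesic curve is a $d_\infty$-limit of elementary curves.

Sums, positive multiples and maxima of elementary curves are elementary, for suitable multiples of $\o$, and $w\mapsto\hat w$ respects these operations. So the differences $\hat w'-\hat w''$, with $w',w''\in\bigcup_B\cP(B\o)$, form a vector lattice $\cal D$ of continuous functions on $\Sigma$. It contains the constants. It also contains the functions $\min(v(\psi),N)$, which separate points. By the Stone-Weierstrass theorem, $\cal D$ is dense in $C^0(\Sigma)$.

\medskip
We shall also need the standard formulas for second derivatives of energies (cf.\ \cite[Section 6]{BBGZ}). Let $\pi$ be the projection $(x,z)\mapsto z$. For a locally bounded subgeodesic $\xi$,
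\begin{equation}\label{second}
dd^cE(\xi_t)={1\over(n+1)V}\,\pi_*(\o+dd^c\xi)^{n+1}.
\end{equation}
Next, let $w\in\cP(\o)$, let $\chi$ be a locally bounded subgeodesic for a K\"ahler form $\theta$, and put
\[
b(t)={1\over V}\sum_{j=0}^{n-1}\int_Xw_t\,\theta\wedge\o_{w_t}^j\wedge\o^{n-1-j}.
\]
Then $|b(t)|\leq C(1+t)$ for $t\geq0$, and
\begin{equation}\label{convex}
\begin{split}
V\,dd^cb&=\pi_*\big(\theta\wedge(\o+dd^cw)^n\big)\geq0,\\
V\,dd^c\Big(b+\int_X\chi_t\MA(w_t)\Big)&=\pi_*\big((\theta+dd^c\chi)\wedge(\o+dd^cw)^n\big)\geq0.
\end{split}
\end{equation}
These formulas hold because $dd^c$ commutes with $\pi_*$, and because forms of bidegree $(n+1,n+1)$ pulled back from $X$ vanish. For bounded potentials, push-forwards agree with fiber integrals by monotone regularization \cite{BT82}. The curves are locally Lipschitz in $t$, uniformly on $X$, so the functions of $t$ appearing here are continuous. They are therefore convex.

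\medskip
We can now construct the measure.

\begin{lemma}\label{measure}
Let $\f$ be asymptotically geodesic. There is a unique Radon probability measure $\mu_\f$ on $\Sigma$ satisfying (\ref{law}) with $\f$ in place of $u$. It has finite energy, and $E^*(\mu_\f)$ is continuous in $\f$ for $d_\infty$. If $\f'$ is also asymptotically geodesic and $w\in\cP(\o)$, then
\begin{gather}
\Big|\int_\Sigma\hat w\,(d\mu_\f-d\mu_{\f'})\Big|\leq C\,d_\infty(\f,\f')^\gamma,\label{weak}\\
{I_\infty(\f,w)\over n+1}\ \leq\ E^*(\mu_\f)-E_\infty(w)+\int_\Sigma\hat w\,d\mu_\f\ \leq\ I_\infty(\f,w).\label{gap}
\end{gather}
\end{lemma}

{\it Proof of Lemma \ref{measure}.} Let $\bar\Sigma\supset\Sigma$ be the compact space of maps $v:\cQ\to[0,\infty]$ which satisfy (\ref{axioms}) and $v(-1)\leq1$. For $t\geq1$, define $\iota_t:X\to\bar\Sigma$ by $\iota_t(x)(\psi)=-\psi(x)/t$. Every $F\in C^0(\bar\Sigma)$ is a uniform limit of functions of finitely many coordinates, so $F\circ\iota_t$ is Borel. Thus
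\[
\int_{\bar\Sigma}F\,d\lambda_t=\int_XF\circ\iota_t\ \MA(\f_t)
\]
defines a Radon probability measure $\lambda_t$. Since $\int v(-1)\,d\lambda_t=1/t$, every weak cluster point of $\lambda_t$ as $t\to\infty$ is carried by $\Sigma$.

For $w\in\cP(\o)$, formula (\ref{hat}) extends $\hat w$ continuously to $\bar\Sigma$, and $\hat w\circ\iota_t=w_t/t$. Hence
\[
\int_{\bar\Sigma}\hat w\,d\lambda_t={1\over t}\int_Xw_t\,\MA(\f_t).
\]
If $\f$ is elementary, then by (\ref{convex}) the integral on the right is a difference of convex functions of linear growth. So the right side has a limit. By (\ref{holder}), replacing $\f$ with $\f'$ changes it by at most $Cd_\infty(\f,\f')^\gamma+o(1)$. Therefore the limit exists for every asymptotically geodesic $\f$. All cluster points of $\lambda_t$ thus agree on $\cal D$, and $\lambda_t$ converges to a measure $\mu_\f$ on $\Sigma$. This proves (\ref{law}) and (\ref{weak}). Uniqueness follows from the density of functions of finitely many coordinates.

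In the same way, the limit
\[
e(\f)=\lim_{t\to\infty}{1\over t}\Big(E(\f_t)-\int_X\f_t\,\MA(\f_t)\Big)
\]
exists when $\f$ is elementary. By (\ref{holder}) and (\ref{holder2}), it exists for every asymptotically geodesic $\f$ and is continuous in $\f$. Now
\[
e(\f)-E_\infty(w)+\int_\Sigma\hat w\,d\mu_\f=\lim_{t\to\infty}{J(\f_t,w_t)\over t}.
\]
By (B), this lies between $I_\infty(\f,w)/(n+1)$ and $I_\infty(\f,w)$. It is thus non-negative, and tends to $0$ as $w\to\f$. Hence $E^*(\mu_\f)=e(\f)$, and (\ref{gap}) follows. Q.E.D.

\bigskip
The following lemma is the key to the existence of a ray with prescribed measure.

\begin{lemma}\label{envelope}
Let $f=w'-w''$, where $w',w''\in\cP(B\o)$. Let $P(f_t)$ be the $\o$-psh envelope of $f_t$ on $X$. For every $\delta>0$ there is $y\in\cP(\o)$ such that $y_t\leq f_t$ for all $t>0$ and
\[
E_\infty(y)\geq\limsup_{t\to\infty}{E(P(f_t))\over t}-\delta.
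\]
\end{lemma}

{\it Proof of Lemma \ref{envelope}.} Choose $K\geq1$ such that $f$ is $K$-Lipschitz in $t$. For $T>0$, define an obstacle for all real $t$ by
\[
f^T_t=\begin{cases}f_0-Kt,&t\leq0,\\ f_t,&0\leq t\leq T,\\ f_T+K(t-T),&t\geq T.\end{cases}
\]
It is $K$-Lipschitz in $t$, and it decreases as $T$ increases. Let
\[
H=K\log(1+e^t)+K\log(1+e^{-t}),\qquad t=-\log|z|^2.
\]
The form $\eta=\o+dd^cH$ extends from $X\times\C^\times$ to a K\"ahler form on $X\times\PP^1$. The function $f^T-H$ is a continuous function of $z\in\PP^1$ and of finitely many bounded quasi-psh functions on $X$, so it is bounded and quasi-continuous. Put
\[
\xi^T=H+P_\eta(f^T-H).
\]
This is invariant under rotations of $z$. It is the largest subgeodesic on $\R$ which lies below $f^T$ outside a pluripolar set. The subgeodesics $P(f_0)-Kt$ and $P(f_T)+K(t-T)$ lie below $f^T$, and hence
\begin{equation}\label{barrier}
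\xi^T_t\geq\max\big(P(f_0)-Kt,\ P(f_T)+K(t-T)\big).
\end{equation}

Consider the region $0<t<T$. There $\xi^T+w''\leq w'$ almost everywhere. Both sides are $(B+1)\o$-psh, so the inequality holds everywhere. By (E), the Monge-Amp\`ere measure of $\xi^T$ in this region is carried by the set $S=\{\xi^T+w''=w'\}$, and
\begin{align*}
(\o+dd^c\xi^T)^{n+1}&\leq{\bf 1}_S\big((B+1)\o+dd^c(\xi^T+w'')\big)^{n+1}\\
&\leq\big((B+1)\o+dd^cw'\big)^{n+1}.
\end{align*}
The last measure does not depend on $T$. Let $\kappa(t)=(B+1)^nE_{(B+1)\o}(w'_t)$. This is a convex function of linear growth, and we denote its slope at infinity by $\kappa_\infty$. By (\ref{second}), the function $E(\xi^T_t)-\kappa(t)$ is concave on $[0,T]$. Put $p(t)=E(P(f_t))$. Using (\ref{barrier}) at the two end points, we obtain, for $0\leq t\leq T$,
\begin{equation}\label{chord}
E(\xi^T_t)\geq\kappa(t)+\Big(1-{t\over T}\Big)(p(0)-\kappa(0))+{t\over T}\,(p(T)-\kappa(T)).
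\end{equation}

As $T\to\infty$, $\xi^T$ decreases to a subgeodesic $\xi$ with $P(f_0)-Kt\leq\xi_t\leq f_t$ for $t>0$. Let $p_\infty=\limsup p(T)/T$, and pass to the limit in (\ref{chord}) along a sequence which realizes it. This gives
\[
E(\xi_t)\geq p_\infty t+(\kappa(t)-\kappa_\infty t)+p(0)-\kappa(0)=p_\infty t+o(t).
\]
The curve $y$ is now obtained by applying Lemma \ref{curves}(i) to $\xi$. Q.E.D.

\bigskip
{\it Proof of Theorem \ref{main}.} Part (a), the finiteness of $E^*(\mu_u)$, and the ``only if'' part of (c) are contained in Lemma \ref{measure}.

Suppose that $u^j,u\in\cR_0(\o)$, that $\mu_{u^j}\to\mu_u$ weakly, and that the energies converge. By (\ref{gap}) with $w=0$ and (A), the distances $d_\infty(0,u^j)$ are bounded. For any $w\in\cP(\o)$, (\ref{gap}) gives
\[
\limsup_jI_\infty(u^j,w)\leq(n+1)\,I_\infty(u,w).
\]
We let $w\to u$ and use the quasi-triangle inequality to get $I_\infty(u^j,u)\to0$. By (\ref{dI}), $d_\infty(u^j,u)\to0$. This proves (c). Applied to a constant sequence, it also proves the injectivity in (b).

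\medskip
It remains to prove surjectivity. Let $\mu$ have finite energy, and put $F(w)=E_\infty(w)-\int\hat w\,d\mu$. Choose $w^j\in\cP(\o)$ such that
\[
\delta_j:=E^*(\mu)-F(w^j)\to0.
\]
After adding multiples of $t$, we may assume that $E_\infty(w^j)=0$. The midpoint of two curves in $\cP(\o)$ is in $\cP(\o)$, so (\ref{midpoint}) yields
\[
c\,I_\infty(w,w')\leq E^*(\mu)-{F(w)+F(w')\over2}.
\]
Taking $w'=0$ shows that $I_\infty(0,w^j)$ is bounded, and so is $d_\infty(0,w^j)$ by (A). Taking $w'=w^k$ and using (\ref{dI}) shows that $w^j$ is a Cauchy sequence. By Lemma \ref{curves}(ii) and (D), it converges to a ray $u\in\cR_0(\o)$. We claim that $\mu_u=\mu$.

Fix $g=g'-g''$ with $g',g''\in\cP(B\o)$, and let $\hat g=\hat g'-\hat g''$. For $|\epsilon|\leq1$, the curve $f=w^j+\epsilon g$ is a difference of elementary curves. If $y$ is given by Lemma \ref{envelope}, then $\hat y\leq\hat w^j+\epsilon\hat g$ by Lemma \ref{curves}(iii). Moreover $E_\infty(y)\leq E^*(\mu)+\int\hat y\,d\mu$. Letting $\delta\to0$ in Lemma \ref{envelope}, we find
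\begin{equation}\label{upper}
\limsup_{t\to\infty}{E(P(f_t))\over t}\leq\delta_j+\epsilon\int_\Sigma\hat g\,d\mu.
\end{equation}

To estimate the left side from below, write $\f_t=P(f_t)$. For $t\geq1$ we have $|\f_t-w^j_t|\leq|\epsilon|\sup|g_t|\leq C|\epsilon|t$, and hence $I(\f_t,w^j_t)\leq C|\epsilon|t$. We use in turn the inequality $J\geq0$, property (E), and (\ref{holder}) for the pairs $(g'_t/B,g''_t/B)$ and $(\f_t,w^j_t)$. For large $t$ this gives
\begin{align*}
E(\f_t)-E(w^j_t)&\geq\int_X(\f_t-w^j_t)\MA(\f_t)=\epsilon\int_Xg_t\,\MA(\f_t)\\
&\geq\epsilon\int_Xg_t\,\MA(w^j_t)-C|\epsilon|^{1+\gamma}t,
\end{align*}
with $C$ independent of $j$ and $\epsilon$. Divide by $t$, let $t\to\infty$, and compare with (\ref{upper}):
\[
\epsilon\int_\Sigma\hat g\,d\mu_{w^j}-C|\epsilon|^{1+\gamma}\leq\delta_j+\epsilon\int_\Sigma\hat g\,d\mu.
\]
Now let $j\to\infty$, using (\ref{weak}). Then let $\epsilon\to0$ through positive and through negative values. We obtain $\int\hat g\,d\mu_u=\int\hat g\,d\mu$. Since $\cal D$ is dense in $C^0(\Sigma)$, it follows that $\mu_u=\mu$. Q.E.D.

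\section{Proof of Theorem \ref{yau}}

We first reduce to elementary curves. By Lemma \ref{estimates}(i), equation (\ref{calabi}) can be solved for any curves $u^i$ of linear growth, and the solution $\f$ has linear growth. Let $\f'$ be the solution for a second family $u'^i$. Then
\[
I_\theta(\f_t,\f'_t)=\sum_ic_i\int_X(\f_t-\f'_t)(\MA(u'^i_t)-\MA(u^i_t)).
\]
By (\ref{change}), we may estimate each term by (\ref{holder}), with $\f_t/A$ and $\f'_t/A$ as the first pair. Together with (\ref{dI}) for $\theta$, this gives
\begin{equation}\label{yauholder}
d_{\infty,\theta}(\f,\f')\leq C\max_i\,d_\infty(u^i,u'^i)^{\gamma^2}.
\end{equation}
Limits of asymptotically geodesic curves are asymptotically geodesic. So, to show that $\f$ is asymptotically geodesic, we may replace the $u^i$ by curves $w^i\in\cP(\o)$.

\medskip
Let then $\nu_t=\sum c_i\MA(w^i_t)=\MA_\theta(\f_t)$, and put
\[
F_t(\chi)=E_\theta(\chi)-\int_X\chi\,d\nu_t,\qquad m(t)=F_t(\f_t).
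\]
By (B), every $\chi\in\cE^1(\theta)$ satisfies
\begin{equation}\label{deficit}
m(t)-F_t(\chi)=J_\theta(\f_t,\chi)\geq{I_\theta(\f_t,\chi)\over n+1}.
\end{equation}
Taking $\chi=0$, we see that $0\leq m(t)\leq Ct$ for large $t$. Choose $T_j\to\infty$ such that $m(T_j)/T_j$ tends to $m_\infty=\limsup m(t)/t$. Choose smooth $\theta$-psh functions $\chi_j$ with
\[
E_\theta(\chi_j)=0,\qquad d_{1,\theta}(\chi_j,\f_{T_j})\leq1,\qquad F_{T_j}(\chi_j)\geq m(T_j)-1.
\]
Let $\xi^j$ be the $\theta$-geodesic on $[0,T_j]$ from $0$ to $\chi_j$. It is bounded and Lipschitz in $t$. With $C$ independent of $j$, it satisfies
\begin{equation}\label{bounds}
E_\theta(\xi^j_t)=0,\qquad\xi^j_t\leq Ct,\qquad d_{1,\theta}(0,\xi^j_t)\leq Ct.
\end{equation}
By (\ref{convex}), there is a convex function $b$ of linear growth, independent of $j$, such that $b(t)+\int\xi^j_t\,d\nu_t$ is convex on $[0,T_j]$. Thus
\[
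b(t)+\int_X\xi^j_t\,d\nu_t\leq\Big(1-{t\over T_j}\Big)b(0)+{t\over T_j}\,\big(b(T_j)-m(T_j)+1\big).
\]
If $b_\infty$ is the slope of $b$ at infinity, it follows that
\begin{equation}\label{almostmax}
\liminf_jF_t(\xi^j_t)\geq m_\infty t+(b(t)-b_\infty t)-b(0)=m_\infty t+o(t).
\end{equation}

By (\ref{bounds}), a subsequence of $\xi^j$ converges in $L^1_{\rm loc}$ to a $\theta$-subgeodesic $\xi$ on $(0,\infty)$. Because of the convexity in $t$, we have $\xi^j_t\to\xi_t$ in $L^1(X)$ for each $t>0$ (see \cite[Section 1]{BBJ}). Hence $\xi_t\leq Ct$, and $E_\theta(\xi_t)\geq0$ by semicontinuity. Moreover
\[
\int_X\xi^j_t\,\MA_\theta(\f_t)\to\int_X\xi_t\,\MA_\theta(\f_t).
\]
Indeed, this is clear if $\f_t$ is replaced by a smooth potential. By (\ref{holder}) and (\ref{bounds}), the error made by this replacement tends to $0$, uniformly in $j$, as the smooth potential tends to $\f_t$.

Consequently (\ref{almostmax}) gives $F_t(\xi_t)\geq m(t)-o(t)$. By (\ref{deficit}), $I_\theta(\f_t,\xi_t)=o(t)$. By Lemma \ref{curves}(ii), $\xi$ is asymptotic to a ray $u_t+ct$ with $u\in\cR_0(\theta)$. Then $I_\theta(\f_t,u_t)=o(t)$, and (\ref{dI}) shows that $d_{\infty,\theta}(\f,u)=0$.

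\medskip
We have proved that the solution $\f$ of (\ref{calabi}) is asymptotic to a unique $u\in\cR_0(\theta)$, for arbitrary rays $u^i$. By (\ref{weak}), $\mu_u=\mu_\f$. By (\ref{law}) and (\ref{calabi}), $\mu_\f=\sum c_i\mu_{u^i}$. When $k=1$, the resulting map $\cR_0(\o)\to\cR_0(\theta)$ preserves the measure of a ray. So does the map obtained by exchanging $\o$ and $\theta$. By Theorem \ref{main} they are inverse to each other, and by (\ref{yauholder}) they are H\"older continuous on bounded sets. Q.E.D.

\section{Proof of Theorem \ref{bergman}}

We use Demailly's approximation \cite{De}. Let $\psi\in\cQ\cap\PSH(X,\o)$, and let $\cI(m\psi)$ be the sheaf of germs $g$ such that $|g|^2e^{-m\psi}$ is integrable. For a fixed large integer $m_0$, put
\[
\psi_m={1\over m+m_0}\log\sum_j|s_j|^2_{h^{m+m_0}},
\]
where the $s_j$ form a basis of $H^0(X,L^{m+m_0}\otimes\cI(m\psi))$, scaled so that $\psi_m\leq0$. The Ohsawa-Takegoshi theorem gives $m\psi\leq(m+m_0)\psi_m+O(1)$. Hence $\psi\leq\psi_m+O(1)$.

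Suppose that $\psi\leq\chi+O(1)$, where $\chi=c\log\sum|g_j|^2_{h^k}$ is algebraic. For large $m$, Skoda's theorem \cite{De} shows that $\cI(m\psi)\subset\cI(m\chi)$ is contained in the $(\lfloor mc\rfloor-n)$-th power of the ideal generated by the $g_j$. Thus
\[
(m+m_0)\,\psi_m\leq{\lfloor mc\rfloor-n\over c}\,\chi+O(1).
\]
These two bounds on $\psi_m$ imply that
\begin{equation}\label{approx}
\lim_{m\to\infty}v(\psi_m)=v^{\rm alg}(\psi)\qquad\hbox{for every }v\in\Sigma.
\end{equation}

Next we compute the measure of a Bergman ray. Such a ray differs from an elementary curve by a bounded function, so Lemma \ref{measure} applies to it. As in \cite{PS}, the computation takes place on a resolution. The result has the same form as the non-Archimedean Monge-Amp\`ere measure of a test configuration \cite{BJ22}.

\begin{lemma}\label{divisorial}
Let $w$ be a Bergman ray (\ref{bray}) with rational $\lambda_j$. Then $\mu_w$ is a finite convex combination of Dirac masses at valuations $v$ which satisfy $v=v^{\rm alg}$ on $\cQ$.
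\end{lemma}

{\it Proof of Lemma \ref{divisorial}.} The measure $\mu_w$ is unchanged if we add a multiple of $t$ to $w$, or replace $(k,\lambda_j,s_j)$ by $(Nk,N\lambda_j,s_j^N)$. So we may assume that the $\lambda_j$ are integers $\leq0$. Let $\cX\to X\times\C$ be a smooth modification, biholomorphic over $\C^\times$, on which the ideal generated by the sections $z^{-\lambda_j}s_j$ becomes principal. We omit pull-backs from the notation, and write $\pi:\cX\to\C$ for the projection. Then $\o+dd^cw$ extends from $\{z\neq0\}$ to a smooth form $\Omega\geq0$ on $\cX$.

Write the central fiber as $\sum_Db_DD$, with $D$ prime. Let $\nu_D$ be the generic Lelong number along $D$, normalized so that $\nu_D(\log|z|^2)=b_D$. Then $v_D(\psi)=\nu_D(\psi)/b_D$ is a valuation.

Let $y\in\cP(\o)$ have all its slopes $a_i\leq0$. The function $Y(x,z)=y_t(x)$ extends to an $\o$-psh function on $X\times\C$, and $\nu_D(Y)=-b_D\,\hat y(v_D)$. The radial function $q=\pi_*(Y\Omega^n)=V\int_Xy_t\MA(w_t)$ satisfies
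\[
dd^cq=\pi_*((\o+dd^cY)\wedge\Omega^n)-\pi_*(\o\wedge\Omega^n).
\]
The part of the current $\o+dd^cY$ carried by the central fiber is $\sum\nu_D(Y)[D]$. So the mass of $dd^cq$ at $0$ is $\sum\nu_D(Y)\int_D\Omega^n$. Since $q$ is a difference of radial subharmonic functions, this mass is the limit of $q/\log|z|^2$ as $z\to0$. The functions $\hat y$ span $\cal D$, and we conclude that
\[
\mu_w={1\over V}\sum_Db_D\Big(\int_D\Omega^n\Big)\,\delta_{v_D}.
\]

Finally, let $a_D$ be the order of vanishing along $D$ of the Jacobian of $\cX\to X\times\C$. Suppose that $|s|^2e^{-m\psi}$ is integrable on $X$. Changing variables near a general point of $D$, we get ${\rm ord}_D(s)+a_D+1\geq m\,\nu_D(\psi)$. Hence $\liminf v_D(\psi_m)\geq v_D(\psi)$. By (\ref{approx}) and homogeneity, $v_D^{\rm alg}=v_D$. Q.E.D.

\bigskip
{\it Proof of Theorem \ref{bergman}.} Suppose that $u$ is a limit of Bergman rays $w$. We may take their weights to be rational. By homogeneity, it suffices to treat $\psi\in\cQ\cap\PSH(X,\o)$. Fix $N>0$, and consider the elementary curves
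\[
y_t=\max(\psi,-Nt),\qquad y^m_t=\max(\psi_m,-Nt).
\]
By Lemma \ref{divisorial} and (\ref{approx}), $\int(\hat y^m-\hat y)\,d\mu_w\to0$ as $m\to\infty$. Since $d_\infty(0,y^m)\leq N$, the estimate (\ref{weak}) holds uniformly in $m$. Letting $w\to u$, we get $\int(\hat y^m-\hat y)\,d\mu_u\to0$. By (\ref{approx}) and dominated convergence, this means that
\[
\int_\Sigma\big(\min(v(\psi),N)-\min(v^{\rm alg}(\psi),N)\big)\,d\mu_u=0.
\]
The integrand is non-negative and $N$ is arbitrary. So $v(\psi)=v^{\rm alg}(\psi)$ almost everywhere.

Conversely, assume this equality for each $\psi$. Let $w\in\cP(\o)$ be as in (\ref{elementary}), and define $w^m$ by replacing each $\psi_i$ with its approximation $(\psi_i)_m$. Then $w^m\in\cP(\o)$ differs from a Bergman ray by a bounded function. Since $w\leq w^m+O(1)$, we have $E_\infty(w^m)\geq E_\infty(w)$. By (\ref{approx}) and dominated convergence, $\int\hat w^m\,d\mu_u\to\int\hat w\,d\mu_u$. Thus the supremum defining $E^*(\mu_u)$ can be computed using only curves of the form $w^m$.

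By (\ref{gap}), there are therefore Bergman rays $\beta^j$ with $I_\infty(u,\beta^j)\to0$. Adding multiples of $t$, we may assume that $E(\beta^j_t)-E(u_t)=o(t)$. By (A) and the quasi-triangle inequality, $d_\infty(0,\beta^j)$ is then bounded. Now (\ref{dI}) gives $d_\infty(u,\beta^j)\to0$. The last assertion of the theorem is immediate from the criterion. Q.E.D.

\end{document}
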